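\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\eps}{\epsilon}
\newcommand{\sS}{\mathsf{s}}
\newcommand{\sT}{\mathsf{t}}
\newcommand{\polylog}{\operatorname{polylog}}

\title{Deterministic Decremental All-Pairs Mincuts\\ in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be an undirected, weighted graph with $n$ vertices and $m$ edges. A Gomory-Hu tree answers all mincut queries on $G$, but only as long as $G$ does not change.

We give a \emph{deterministic} data structure that processes any sequence of edge deletions in total time $m^{1+o(1)}$ and returns a $(2+\eps)$-approximate mincut for \emph{any} queried pair of vertices in polylogarithmic time. Earlier all-pairs data structures with almost-linear total time have approximation ratio $m^{o(1)}$, and the best total time for a constant ratio was $\tilde O(n^2)$, with randomization.

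The result has two components:
\begin{itemize}
\item a decremental version of the Isolating Cuts Lemma, which watches for small cuts around many terminals at once, and
\item a reduction from all-pairs mincuts to this problem that loses the factor $2+\eps$ only once, however deep its recursion is.
\end{itemize}
Some approximation is necessary. Under SETH, comparing connectivities exactly against a single fixed threshold already takes $n^{2-o(1)}$ total time on sparse graphs.
\end{abstract}

\section{Introduction}

The edge connectivity $\lambda_G(x,y)$ of two vertices in an undirected, weighted graph is the least weight of a cut separating them. Gomory and Hu \cite{GH61} showed that one tree encodes a mincut for every pair. This tree can now be built in almost-linear time \cite{ALPS23}, and by the work of Abboud, Kyng, Li, Panigrahi, Probst Gutenberg, Saranurak, Yuan and Yuan \cite{AKL+25} it can be built deterministically. So in a static graph, all pairs cost essentially no more than one pair.

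In a changing graph the two problems are far apart. For \emph{one} pair, a $(1+\eps)$-approximate maxflow value can be maintained under edge deletions in total time $m^{1+o(1)}$ \cite{BCK+24}. For \emph{all} pairs, that time bound is known only with approximation ratio $m^{o(1)}$ \cite{GRST21,BCK+24}. Goranci, Kyng, Probst Gutenberg, Zhao and Z\"ocklein \cite{GKP+26} recently obtained ratio $1+\eps$ in total time $\tilde O(n^2)$. This is near-optimal for dense graphs. On sparse graphs it is no faster than building a new Gomory-Hu tree after every deletion, and we know of no earlier constant-factor approximation that is faster.

\paragraph{Our Contribution.} We obtain a small constant ratio in almost-optimal time at every density.

\begin{theorem}\label{thm:main}
Let $G$ be an undirected $m$-edge graph with polynomially-bounded positive integer weights that undergoes edge deletions, and let $\eps\ge 1/\polylog m$. There is a deterministic data structure with total update time $m^{1+o(1)}$, including preprocessing, that answers the following query in worst-case time $\polylog m$. Given vertices $x\neq y$, it returns a number $\tilde\lambda$ and a pointer to an explicitly stored $(x,y)$-cut $S$ such that, in the current graph,
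\[
\lambda_G(x,y)\le\delta_G(S)\le\tilde\lambda\le(2+\eps)\,\lambda_G(x,y).
\]
\end{theorem}

Here $\delta_G(S)$ is the weight of the cut. Since the data structure is deterministic, the deletions may depend on its answers.

For one pair, \cite{BCK+24} can even decide \emph{exactly} when the connectivity falls below a given threshold $k$. One might hope to maintain the $k$-edge-connected components in the same way. A short reduction rules this out.

\begin{theorem}\label{thm:lb}
Assume the Strong Exponential Time Hypothesis (SETH), and fix $c>0$. No algorithm solves the following problem in time $O(n^{2-c})$. The input is a graph with $n$ vertices, $O(n)$ edges and polynomially-bounded weights, one number $k$, and a sequence of $O(n)$ edge deletions and queries ``is $\lambda(x,y)\ge k$?''. The task is to answer the queries.
\end{theorem}

Theorem~\ref{thm:main} stops short of a dynamic Gomory-Hu tree in three respects. Its cuts do not form a tree, it does not handle insertions, and its ratio is $2+\eps$ rather than $1+\eps$. We do not know whether the constant $2$ can be lowered.

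\paragraph{Technical Contribution.} The proof of Theorem~\ref{thm:main} rests on two ideas.
\begin{enumerate}
\item The static algorithms localize their work by uncrossing with exact mincuts, which may move arbitrarily after one deletion. We uncross instead with the level sets of a smoothed dual solution. The error is proportional to the size of the set being uncrossed, and not to the value of the flow. Moreover, the level sets move little over the whole deletion sequence. Each terminal can therefore be given a region of its own that only grows, and the regions have almost-linear total size.
\item We arrange these local searches in a hierarchy where the graph on every level only loses edges and splits vertices. A set that is small and has a light boundary is handed to a recursive call. Boundaries are always measured in the input graph, so the error does not build up along the recursion.
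\end{enumerate}
Section~\ref{sec:overview} explains both in more detail.

\subsection{Related Work}

\paragraph{Dynamic Maxflow.} Table~\ref{tab} lists the closest results for general weighted graphs. For planar graphs, see \cite{FGM+26}. Dahlgaard \cite{Dah16} proved conditional lower bounds for maintaining the exact maxflow value of one pair under insertions or deletions; see also \cite{SW26}. Theorem~\ref{thm:lb} is a reduction of this kind. Its one extra ingredient is a path that lets a single threshold be used for many tests.

\begin{table}[h]
\centering\small
\begin{tabular}{|c|c|c|c|c|c|}
\hline
\textbf{Reference}&\textbf{Pairs}&\textbf{Updates}&\textbf{Ratio}&\textbf{Det./Rand.}&\textbf{Time}\\\hline
\cite{BCK+24}&one&deletions&$1+\eps$&Det.&$m^{1+o(1)}$ total\\\hline
\cite{BCK+24}&all&fully dynamic&$m^{o(1)}$&Det.&$m^{o(1)}$ amortized\\\hline
\cite{GHK+26}&all&fully dynamic&$\polylog n$&Rand.&$O(n^{0.001})$ amortized\\\hline
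\cite{GKP+26}&all&partially dynamic&$1+\eps$&Rand.&$\tilde O(n^2)$ total\\\hline
\textbf{This work}&all&deletions&$2+\eps$&Det.&$m^{1+o(1)}$ total\\\hline
\end{tabular}
\caption{Dynamic maxflow in undirected, weighted graphs, for constant $\eps$.}\label{tab}
\end{table}

\paragraph{Techniques We Build On.} The Isolating Cuts Lemma is due to Li and Panigrahi \cite{LP20} and to Abboud, Krauthgamer and Trabelsi \cite{AKT21}. We derandomize it with expander decompositions and hashing, as in \cite{LP20,AKL+25}. Uncrossing with approximate mincuts goes back to the fair cuts of \cite{LNPS23}. Minimizing a barrier function by toggling min-ratio cuts is the method of \cite{BCK+24}, and our use of one fixed smooth potential is close to that of Li and Wice \cite{LW26}. The constant $2$ arises as in Matula's static approximation of the global mincut \cite{Mat93}, which alternates between contracting well-connected vertices and comparing degrees with their average.

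\section{Overview}\label{sec:overview}

We describe the data structure from the top down. The technical sections go in the opposite order. Fix a threshold $k$. For each queried pair it suffices either to exhibit a cut of weight about $2k$ or to certify that the connectivity is at least about $k$.

\subsection{All-Pairs Mincuts via Local Cuts (see Section~\ref{sec:allpairs})}

Suppose there are $N$ terminals. Split the graph repeatedly along cuts of weight below $k$ that separate terminals, until the terminals in each part are $k$-connected. There are fewer than $N$ splits, so the boundaries of the parts sum to less than $2kN$. Hence only $(1-\Omega(\eps))N$ parts have boundary above $(2+\eps)k$. For each such part we glue its terminals into one terminal of the next level, where we start again with the whole graph. After $O(\eps^{-1}\log n)$ levels few terminals remain, and we watch every pair of them directly.

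A part with a light boundary answers all queries with exactly one endpoint inside it. Queries with both endpoints inside are harder, since later deletions may break the part into pieces with heavier boundaries. Returning those pieces to the hierarchy would require new gluing, which a decremental algorithm cannot afford. We therefore release a light part only when it is also smaller than the current graph by a factor $2^{\sqrt{\log n}}$, and then we recurse on it.

To find the splits, we first delete edges of total weight $\eps kN$ so that every remaining cluster is an expander. In a cluster, every cut of weight below $k$ has a side with $n^{o(1)}$ terminals and $n^{1+o(1)}/N$ vertices. It remains to notice when such a \emph{local} cut appears around a terminal.

\subsection{Local Cuts (see Section~\ref{sec:local})}

We cannot run a decremental flow algorithm on the whole graph for each terminal. The static Isolating Cuts Lemma avoids this cost with $O(\log N)$ mincuts, one for each bit of the terminals' names. The sides on which a vertex lies spell a name, and the cut of terminal $i$ can be found among the vertices that spell $i$. We let the region of terminal $i$ consist of all vertices that have \emph{ever} spelled $i$, and run one flow algorithm on each region. This is efficient provided that vertices rarely change sides.

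\subsection{Soft Mincuts (see Section~\ref{sec:soft})}

A mincut minimizes $\sum_e w_e|x_e|$, where $x_e$ is the difference of vertex potentials across $e$. We subtract the term $\mu\ln(1+w_e|x_e|/\mu)$ for each edge and maintain a nearly stationary point. Deletions cannot increase this objective, which bounds the total movement of the potentials. Stationarity says that each edge is saturated up to about $\mu/|x_e|$, while a random level set cuts it with probability $O(|x_e|)$. Uncrossing a set $Y$ with a random level set thus costs only $O(\mu|Y|)$.

\section{Preliminaries}

\paragraph{Graphs and Cuts.} All graphs are undirected and may have parallel edges. We write $\partial Y$ for the set of edges with exactly one endpoint in $Y$, and $\delta_H(Y)$ for their weight in the graph $H$. The function $\delta_H$ is submodular.

We may assume that the input graph has no isolated vertices. We replace each vertex by a path with one node per incident edge, and give the path edges a weight larger than the total weight of the input. The first node of the path represents the vertex. This preserves connectivities, and a cut of the new graph induces a cut of the old graph that is no heavier. From now on $G$ is the new graph. It has maximum degree $3$ and $n=O(m)$ nodes, which we call \emph{points}. We assume $1/\polylog n\le\eps\le1/10$ and prove the ratio $2+O(\eps)$.

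When working with a threshold $k$, we replace every weight $w$ by $\min\{w,3k\}$. This does not affect cuts of weight below $3k$.

\paragraph{Glued Graphs.} A \emph{glued graph} is a subgraph of $G$ together with a partition of its points into \emph{blocks}. A set of points is \emph{closed} if it is a union of blocks. Its size $|Y|$ is its number of points. Some blocks are \emph{terminals}. An \emph{update} is one of the following:
\begin{itemize}[nosep]
\item deleting an edge;
\item splitting a block into two halves, of which the smaller is listed;
\item declaring a non-terminal block to be a new terminal.
\end{itemize}
When a terminal is split, the update names the half that remains this terminal. The other half is not a terminal.

\begin{fact}\label{fact:half}
Consider disjoint sets with nonnegative integer weights. Over time, sets gain weight and are split in two, and the total weight never exceeds $\rho$. Then the weights of the lighter halves of all splits sum to $O(\rho\log 2\rho)$.
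\end{fact}
\begin{proof}
Sum $z\log_2z$ over the weights $z$ of the sets. A split lowers this sum by at least the lighter weight. A unit of new weight raises it by $O(\log2\rho)$.
\end{proof}

\paragraph{Dynamic Data Structures.} We use two results of van den Brand, Chen, Kyng, Liu, Meierhans, Probst Gutenberg and Sachdeva. We count arithmetic operations at unit cost. Both results will be applied with capacities whose ratio is polynomial in the size of the instance.

\begin{theorem}[Min-ratio cuts; Definition 5.2 and Theorem 5.4 in \cite{BCK+24}, as stated in \cite{LW26}]\label{thm:ratio}
Consider a graph of size $O(T)$ with capacities $u_e\in[T^{-O(1)},T^{O(1)}]$, polynomially-bounded vertex gradients $\bar g$ summing to zero, vertex potentials $y$, and a parameter $\Delta$. There is a deterministic data structure that supports edge insertions, edge deletions, moving gradient between two vertices, and queries to $y$, each in amortized time $T^{o(1)}$. For some $\alpha=T^{o(1)}$, it maintains numbers $g^*\le0<u^*$ and an implicit vertex set $C$ with
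\[
\bar g(C)=g^*,\qquad u(\partial C)\le u^*,\qquad \frac{g^*}{u^*}\le\frac1\alpha\min_{Y}\frac{\bar g(Y)}{u(\partial Y)}.
\]
In the same amortized time it supports $\textsc{Toggle}(\eta)$ for $0<\eta\le1/u^*$. This adds $\eta$ to $y$ on $C$, and returns a set containing every edge $e$ whose potential difference has changed by at least $\Delta/u_e$ since $e$ was inserted or last returned. The first $j$ toggles return $jT^{o(1)}/\Delta$ edges in total.
\end{theorem}

\begin{theorem}[Tree cut sparsifiers \cite{BCK+24}]\label{thm:tree}
Let $H$ be a graph with $T$ edges and polynomially-bounded capacities that undergoes $\tilde O(T)$ edge insertions and deletions. In deterministic total time $T^{1+o(1)}$ one can maintain a capacitated tree $\mathcal T$ with $V(H)\subseteq V(\mathcal T)$ such that, for some $q=T^{o(1)}$ and all disjoint $A,B\subseteq V(H)$,
\[
\operatorname{mincut}_H(A,B)\le\operatorname{mincut}_{\mathcal T}(A,B)\le q\cdot\operatorname{mincut}_H(A,B).
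\]
\end{theorem}

\section{Soft Mincuts}\label{sec:soft}

This section provides our substitute for an exact mincut. A \emph{network} is a glued graph together with two extra vertices $\sS,\sT$ and some edges from points to them. Some of these edges, including all edges at $\sS$, are called \emph{pins}. A pin belongs to a block. When the block splits, the update names the half that keeps the pin, and the pin is moved to a point of that half. Each block has at most one pin, each point has at most four other edges, and all weights are at most $3k$. So at most $5|Y|$ edges are incident to a closed set $Y$.

A network undergoes edge deletions, block splits, and two more operations:
\begin{itemize}[nosep]
\item \emph{pinning}: insert a pin of weight at most $k$;
\item \emph{growing}: add a block $B$ of new points, redirect some edges from $\sT$ to points of $B$, and add some edges inside $B\cup\{\sT\}$.
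\end{itemize}

\begin{lemma}[Soft Mincut Lemma]\label{lem:soft}
Let $\mathcal N$ be a network that starts with no edge at $\sS$, never has more than $M$ points, and undergoes at most $p\ge1$ pinnings. Let $0<\mu\le k$ and $T=M+pk/\mu$. In deterministic total time $T^{1+o(1)}$ we can maintain a potential $\pi$ that is constant on blocks, has $\pi(\sS)=1$ and $\pi(\sT)=0$, and can be queried in amortized time $T^{o(1)}$. Write $X_\theta=\{v:\pi(v)>\theta\}$. After each operation the following hold.
\begin{enumerate}
\item\label{it:opt} Let $Y$ be closed, and let $\theta$ be uniform in a subinterval of $(0,1)$ of length $0.1$. Then
\[
\mathbb E[\delta_{\mathcal N}(X_\theta)-\delta_{\mathcal N}(X_\theta\cup Y)]\le150\mu|Y|
\quad\text{and}\quad
\mathbb E[\delta_{\mathcal N}(X_\theta)-\delta_{\mathcal N}(X_\theta\setminus Y)]\le150\mu|Y|.
\]
\item\label{it:label} Every block has an explicit label in $\{0,1\}$, which is $1$ if $\pi\ge0.7$ and $0$ if $\pi\le0.3$. The halves of a split block inherit its label. Summed over all label changes, the sizes of the relabeled blocks total $T^{1+o(1)}$.
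\end{enumerate}
\end{lemma}

\subsection{Maintaining the Potential}

Scale the weights so that $\mu=1$, and then add $1$ to each weight. Join every point to both $\sS$ and $\sT$ by \emph{wall edges} of weight $W=100T^2$. The walls add the same amount to every $(\sS,\sT)$-cut. Let $L=\ln(1+W)$.

Orient the edges arbitrarily, and let $x_e$ be the difference of $\pi$ across $e$. For an edge of weight $w_e$ define
\[
\psi_e(x)=w_e|x|-\ln(1+w_e|x|),\qquad d_e(x)=1/w_e+|x|,\qquad\sigma_e=1/d_e(x_e).
\]
Then $\psi_e'(x)=\operatorname{sign}(x)\,(w_e-1/d_e(x))$ and $\psi_e''(x)=1/d_e(x)^2$. Our objective is
\[
\Phi=\sum_e\psi_e(x_e)-(W-2L)\cdot(\text{number of points}).
\]

\paragraph{Algorithm.} All points, including those added by growing, start at potential $0$. The two halves of a split block keep its potential.

We run Theorem~\ref{thm:ratio} with $\Delta=1/(100\alpha)$. Its graph has one vertex per block and one vertex $r$ that stands for both $\sS$ and $\sT$. Edges inside a block are omitted, since they have $x_e=0$. We allocate $\lceil T\rceil$ vertices for blocks in advance. An unused one has gradient $0$ and is attached to $r$ by an edge of capacity $1$. The potential of a block $B$ is $y(B)-y(r)$ plus a constant, which is fixed when its vertex comes into use.

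To \emph{refresh} an edge $e$, we record $\bar x_e=x_e$, reinsert $e$ with capacity $u_e=1/d_e(\bar x_e)$, and set its contribution to the gradients of its endpoints to $\pm\psi_e'(\bar x_e)$. We refresh an edge whenever it is created or moved. In a split, only the edges of the smaller half and possibly the pin are moved. By Fact~\ref{fact:half}, the operations on $\mathcal N$ cause $\tilde O(T)$ refreshes.

Initially and after each operation we run the following loop:
\begin{quote}
While $g^*/u^*\le-1/(4\alpha)$, call $\textsc{Toggle}(\Delta/u^*)$ and refresh the returned edges.
\end{quote}
Whenever a wall edge is refreshed, we set the label of its block to $1$ if $\pi\ge0.6$ and to $0$ if $\pi\le0.4$.

\paragraph{Analysis.} Between iterations of the loop, every edge satisfies $|x_e-\bar x_e|\le\Delta d_e(\bar x_e)$. Since $d_e$ is $1$-Lipschitz and $\psi_e''=1/d_e^2$,
\begin{equation}\label{eq:stable}
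|x-\bar x_e|\le2\Delta d_e(\bar x_e)\quad\Longrightarrow\quad|\psi_e'(x)-\psi_e'(\bar x_e)|\le3\Delta u_e .
\end{equation}

\begin{claim}\label{clm:steps}
At all times $\pi\in[-1,2]$. The total number of toggles is $T^{1+o(1)}$.
\end{claim}
\begin{proof}
A toggle changes $x_e$ only for $e\in\partial C$, and by $\Delta/u^*\le\Delta d_e(\bar x_e)$. So \eqref{eq:stable} applies throughout the move, and $\Phi$ changes by at most
\[
\frac{\Delta}{u^*}\,(g^*+3\Delta u^*)\le-\frac{\Delta}{5\alpha}.
\]

Suppose a point has a potential at distance $z$ from $[0,1]$. Its two walls contribute at least
\[
W(1+2z)-2\ln(1+W(1+z))\ge W-2L+Wz.
\]
All other terms are nonnegative. Hence $\Phi\ge0$, and $\Phi\le W$ implies $\pi\in[-1,2]$.

Deletions and splits do not increase $\Phi$. Each point adds exactly $L$ when it appears, and the other edges created or redirected by growing add nothing. While $\pi\in[-1,2]$, a pinning adds at most $2(k+1)\le4k$. These increases sum to at most $(L+4)T\le W$. By induction $\pi$ stays in $[-1,2]$, and there are at most $5\alpha(L+4)T/\Delta$ toggles.
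\end{proof}

In particular $u_e\in[1/4,W]$, so Theorem~\ref{thm:ratio} applies. The running time and the number of refreshes are $T^{1+o(1)}$.

\begin{proof}[Proof of Lemma~\ref{lem:soft}]
For a closed set $Z$, let $g(Z)$ be the derivative of $\Phi$ when $\pi$ is raised on $Z$. When the loop stops, every cut has ratio above $-1/4$. Applying this to $Z$ and its complement gives $|\bar g(Z)|\le u(\partial Z)/4$. By \eqref{eq:stable} and $u_e\le(1+\Delta)\sigma_e$,
\begin{equation}\label{eq:stat}
|g(Z)|\le(1/4+3\Delta)\,u(\partial Z)\le\sigma(\partial Z).
\end{equation}

For Property~\ref{it:opt}, take $Z=Y\setminus X_\theta$. Let $E_1$ be the set of edges between $Z$ and $X_\theta$, and let $E_2=\partial Z\setminus E_1$. An edge of $E_1$ has its lower endpoint in $Z$, so it contributes $-(w_e-\sigma_e)$ to $g(Z)$. An edge of $E_2$ contributes at most $w_e-\sigma_e$. Thus \eqref{eq:stat} gives
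\[
w(E_1)-w(E_2)\le2\sigma(E_1).
\]
The left side equals $\delta(X_\theta)-\delta(X_\theta\cup Y)$ in the modified network. The walls cancel in it, and undoing the added $1$'s changes it by at most $5|Y|$. On the right side, at most $7|Y|$ edges are incident to $Y$. Each lies in $E_1$ with probability at most $10|x_e|$, and $|x_e|\sigma_e\le1$. So the right side has expectation at most $140|Y|$. This proves the first inequality. The second follows in the same way from $Z=Y\cap X_\theta$ and the other sign in \eqref{eq:stat}.

For Property~\ref{it:label}, note that a wall edge has $d_e\le3$. Between iterations, the potential of a point is therefore within $0.03$ of its value at the last refresh of either of its walls. If $\pi\ge0.7$ now, then that refresh set the label to $1$, and the potential has stayed above $0.6$ since. The case $\pi\le0.3$ is symmetric. Between two label changes of a point its potential moves by at least $0.2$, which forces a refresh of its walls. We charge the change to that refresh.
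\end{proof}

\subsection{Uncrossing and Monitors}

\begin{lemma}\label{lem:uncross}
In the setting of Lemma~\ref{lem:soft}, let $\delta$ denote the cut function of $\mathcal N-\sS$. Let $Y$ be a closed set whose only edge to $\sS$ is a pin of weight $\kappa$ at a block $v$. Then every subinterval of $(0,1)$ of length $0.1$ contains a $\theta$ with
\[
\delta(Y\cap X_\theta)+\kappa\cdot\mathbf 1[v\not\subseteq X_\theta]\le\delta(Y)+150\mu|Y|.
\]
The same holds with $\sT$ in place of $\sS$ and the complement of $X_\theta$ in place of $X_\theta$.
\end{lemma}
\begin{proof}
Choose $\theta$ with $\delta_{\mathcal N}(X_\theta)-\delta_{\mathcal N}(X_\theta\cup Y)\le150\mu|Y|$. Submodularity for $Y\cup\{\sS\}$ and $X_\theta$ gives
\[
\delta_{\mathcal N}((Y\cap X_\theta)\cup\{\sS\})\le\delta_{\mathcal N}(Y\cup\{\sS\})+150\mu|Y|.
\]
Subtract from both sides the weight of the other edges at $\sS$. The version for $\sT$ uses the second inequality of Property~\ref{it:opt}.
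\end{proof}

The next lemma solves the single-pair threshold problem approximately, for graphs whose vertices may also split and whose point set may grow.

\begin{lemma}[Monitors]\label{lem:monitor}
Consider a network with no edge at $\sS$ and with a designated terminal $v$. It undergoes deletions, splits and growing, and ends with $M$ points. There is a deterministic algorithm, called a \emph{monitor}, with total time $(M/\eps)^{1+o(1)}$. It may at some time \emph{fire}, which means that it outputs a closed set $Y\supseteq v$ with $\delta(Y)<k$ and stops. Until it fires, every closed $Y\supseteq v$ has $\delta(Y)>(1-\eps)k$.
\end{lemma}
\begin{proof}
By restarting whenever the number of points doubles, we may assume that $M$ is known. Pin $v$ to $\sS$ with weight $\kappa=(1-\eps/2)k$, and apply Lemma~\ref{lem:soft} with $\mu=\eps k/(400M)$. Then $150\mu M<\eps k/2$. Query $\pi(v)$ initially and after each operation.

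If $\pi(v)\le1/2$, then Lemma~\ref{lem:uncross} with $\theta\in[0.6,0.7]$ gives $\delta(Y)\ge\kappa-150\mu M>(1-\eps)k$ for every closed $Y\supseteq v$.

If $\pi(v)>1/2$, apply the second inequality of Property~\ref{it:opt} to the set of all points. Some $\theta\in[0.3,0.4]$ has $\delta_{\mathcal N}(X_\theta)\le\kappa+150\mu M<k$. We find it by sorting the points by potential, and fire with $X_\theta\setminus\{\sS\}$.
\end{proof}

A \emph{pair monitor} for two terminals $v,v'$ of a glued graph is a monitor for $v$ in which $v'$ is pinned to $\sT$ with weight $k$. If it fires, its set has weight below $k$ and hence separates $v$ from $v'$. Until then, every closed set that separates them has weight above $(1-\eps)k$.

\section{Local Cuts via Soft Mincuts}\label{sec:local}

We now prove the decremental counterpart of the Isolating Cuts Lemma, in the form that we need.

\begin{lemma}[Local Cut Lemma]\label{lem:local}
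Let $H$ be a glued graph on $n_H$ points that undergoes updates and has at most $N$ terminals in total. Let $a=n^{o(1)}$ and $M\le n^{1+o(1)}$ be positive integers. There is a deterministic algorithm with total time $(n_H+NM)\,n^{o(1)}$ that \emph{reports} some of the terminals, each at most once, such that:
\begin{enumerate}
\item A terminal $v$ is reported together with a closed set $Y\supseteq v$ with $\delta_H(Y)<k$ and $|Y|\le M/\eps$.
\item After each update, no unreported terminal lies in a closed set $Y$ that has $\delta_H(Y)\le(1-3\eps)k$, at most $M$ points, and at most $a$ terminals.
\end{enumerate}
\end{lemma}

\paragraph{Algorithm.} Number the terminals $1,\dots,N$ in order of arrival, and let $b=\lceil\log_2(N+1)\rceil$. Let $\mathcal A$ consist of all residue classes modulo each of the first $ab$ primes, so $|\mathcal A|=n^{o(1)}$. The difference of two distinct numbers in $[N]$ has fewer than $b$ prime factors. Hence for every $I\subseteq[N]$ with $|I|\le a$ and every $i\in I$, some $A\in\mathcal A$ has $A\cap I=\{i\}$.

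For each $A\in\mathcal A$ and each bit position $\ell\le b$, apply Lemma~\ref{lem:soft} to a copy of $H$, with $\mu=\eps k/(150bM)$. When a terminal $i\in A$ arrives, pin it with weight $k$: to $\sS$ if bit $\ell$ of $i$ is $1$, and to $\sT$ otherwise. For fixed $A$, the $b$ labels of a block are the bits of a number, its \emph{$A$-signature}.

For each $i\in[N]$ we keep a \emph{region} $Z_i$, even before terminal $i$ arrives. Initially and after each update, every block that has $A$-signature $i$ for some $A$ is added to $Z_i$, unless it is there already. Nothing is ever removed. Since blocks only split, $Z_i$ is always closed.

As soon as terminal $i$ exists and lies in $Z_i$, we start a monitor for it. Its network is obtained from $H$ by merging all points outside $Z_i$ into $\sT$, and joining each point of $Z_i$ to $\sT$ by an extra edge of weight $\eps k/M$. Adding a block to $Z_i$ is a growing operation. When the monitor fires with a set $Y$, we report terminal $i$ with $Y$.

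\paragraph{Correctness Analysis.} A reported set satisfies $\delta_H(Y)+\eps k|Y|/M<k$, which gives the first property.

For the second, let terminal $i$ lie in a set $Y$ as described. Choose $A\in\mathcal A$ that contains $i$ and no other terminal of $Y$. We shrink $Y$ once for each bit $\ell$, by applying Lemma~\ref{lem:uncross} in the network for $(A,\ell)$:
\begin{itemize}[nosep]
\item if bit $\ell$ of $i$ is $1$, replace $Y$ by $Y\cap X_\theta$ for the $\theta\in[0.7,0.8]$ given by the lemma;
\item otherwise, replace $Y$ by $Y\setminus X_\theta$ for the $\theta\in[0.2,0.3]$ given by the lemma.
\end{itemize}
The only pin at $Y$ is that of terminal $i$, so the function $\delta$ of the lemma agrees with $\delta_H$ on subsets of $Y$. Each step adds at most $150\mu M=\eps k/b$ to $\delta_H(Y)$. The right side in Lemma~\ref{lem:uncross} therefore stays below $\kappa=k$, so terminal $i$ is never lost.

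By Property~\ref{it:label} of Lemma~\ref{lem:soft}, every block of the final set has $A$-signature $i$. So this set lies in $Z_i$, and the monitor of terminal $i$ has been started. In its network the set has weight at most $(1-2\eps)k+\eps k$. Hence the monitor has fired.

\paragraph{Runtime Analysis.} Each of the $n^{o(1)}$ instances of Lemma~\ref{lem:soft} has $T=n_H+\tilde O(NM/\eps)$. After initialization, a block enters a region only when one of its labels changes. So $\sum_i|Z_i|\le(n_H+NM)\,n^{o(1)}$ at the end, which bounds the time of the monitors. Each point keeps a list of the regions that contain it, so an update is forwarded only to the monitors that it affects. This proves Lemma~\ref{lem:local}.

\section{All-Pairs Mincuts via Local Cuts}\label{sec:allpairs}

Section~\ref{sec:exp} makes all light cuts local. Section~\ref{sec:dec} uses this to maintain one level of the hierarchy, and Section~\ref{sec:final} assembles the levels.

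All partitions in this section consist of closed sets, start with a single part, and change only by splitting a part in two. The \emph{cost} of a split is the weight of the edges between its two sides at that moment. Each split is announced by listing one side.

\subsection{Expander Decompositions}\label{sec:exp}

\begin{lemma}\label{lem:exp}
There is an integer $a=n^{o(1)}$ with the following property. Let $H$ be a glued graph on $n_H$ points that undergoes updates and has at most $N\le n_H$ terminals in total. Let $\nu=a\lceil n_H/N\rceil$. In deterministic total time $n_H\,n^{o(1)}$ we can maintain a partition into \emph{clusters} such that:
\begin{enumerate}
\item The splits have total cost at most $\eps kN$.
\item If a cluster $C$ has more than $\nu$ points and a closed $Y\subseteq C$ has $\delta_{H[C]}(Y)<k$, then one of $Y$ and $C\setminus Y$ has at most $a\nu$ points and at most $a$ terminals.
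\end{enumerate}
\end{lemma}
\begin{proof}
We cut along sparse cuts for as long as we find any. Let $q=n^{o(1)}$ bound the quality in Theorem~\ref{thm:tree} for all graphs of size $O(n)$, and let $a=\lceil c\,q\log n/\eps\rceil$ for a large constant $c$. Put $\phi=k/(a\nu)$ and
\[
\rho(Y)=|Y|+\nu\cdot(\text{number of terminals in }Y).
\]
The total measure is at most $2\nu N$. We store the measure $\nu$ of a terminal at one of its points.

For a cluster $C$ with more than $\nu$ points, we run Theorem~\ref{thm:tree} on an auxiliary graph $H'$. It consists of the edges of $H[C]$ with their weights raised by $\phi$, a fixed path through $C$ with edges of weight $\phi$, and a path through each block with edges of weight $6q\phi(1+\nu)|C|$. As $q\le a\le\nu<|C|$, all weight ratios are polynomial in $|C|$. By Fact~\ref{fact:half}, the block paths need $\tilde O(|C|)$ changes in total.

Root the tree at a centroid with respect to $\rho$. Suppose some tree edge has capacity below $6q\phi\,\rho(Y)$, where $Y$ is the set of points of the cluster below it. Then no block path crosses $Y$, so $Y$ is closed. Also $\delta_{H[C]}(Y)<6q\phi\,\rho(Y)$ and $\rho(Y)\le\rho(C\setminus Y)$. We split $C$ and give $Y$ a new data structure. The cluster $C\setminus Y$ keeps the old one, in which the points of $Y$ get measure $0$ and lose all edges except those of the fixed path.

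A top tree \cite{AHLT05} finds the centroid and such an edge in polylogarithmic time, and lists $Y$ in polylogarithmic time per point. For this, each node of the top tree stores its measure and, for each of its boundary vertices as the root, the minimum of capacity minus $6q\phi$ times the measure below. It stores this minimum separately for the edges on and off its boundary path.

By Fact~\ref{fact:half}, the values $\rho(Y)$ sum to $O(\nu N\log n)=n_H\,n^{o(1)}$. This bounds the running time. It also bounds the total cost by $O(q\phi\nu N\log n)\le\eps kN$.

Now suppose that no tree edge qualifies, and let $Y\subseteq C$ be closed. Write $z=\min\{\rho(Y),\rho(C\setminus Y)\}$. If a set of tree edges separates $Y$ from $C\setminus Y$, then one of these two sets lies entirely below those edges. So their capacity is at least $6q\phi z$. Hence
\[
6\phi z\le\operatorname{mincut}_{H'}(Y,C\setminus Y)\le\delta_{H[C]}(Y)+5\phi\min\{|Y|,|C\setminus Y|\}\le\delta_{H[C]}(Y)+5\phi z.
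\]
If $\delta_{H[C]}(Y)<k$, then $z<k/\phi=a\nu$.
\end{proof}

\subsection{The Decomposition Lemma}\label{sec:dec}

\begin{lemma}\label{lem:dec}
Let $H$ be a glued graph on $n_H$ points that undergoes updates and has at most $N\le n_H$ terminals in total. In deterministic total time $n_H\,n^{o(1)}$ we can maintain a partition $\mathcal P$ such that:
\begin{enumerate}
\item\label{it:cost} The splits have total cost at most $(1+\eps)kN$.
\item\label{it:conn} After each update, no closed set $Y$ with $\delta_H(Y)\le(1-3\eps)k$ separates two terminals that lie in the same part.
\end{enumerate}
\end{lemma}

\paragraph{Algorithm.} Maintain the clusters of Lemma~\ref{lem:exp}. Let $H^\circ$ be $H$ without the edges between clusters. Run Lemma~\ref{lem:local} on $H^\circ$ with the same $a$ and with $M=a\nu$.

Over time we set aside disjoint closed sets, called \emph{pieces}. The \emph{core} of a cluster is the set of its points that lie in no piece. The partition $\mathcal P$ consists of the nonempty cores and a partition of each piece. A new piece is a single part. After each update we apply the following rules, in this order.
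\begin{enumerate}[label=(R\arabic*)]
\item When a cluster is split, split its core accordingly. Pieces are not affected.
\item When a cluster has at most $\nu$ points, make its core a piece.
\item When a terminal in a core $P$ is reported with a set $Y$, split $Y\cap P$ off $P$ and make it a piece.
\item For each part inside a piece $Q$, keep its terminals in a list, and run a pair monitor on $H[Q]$ for every two consecutive ones. When one fires with a set $Y$, split the part along $Y$. Move the terminals of the side with fewer terminals to a new list. Then start and discard monitors so that exactly the consecutive pairs are watched.
\end{enumerate}

\paragraph{Correctness Analysis.} The splits of (R1) cost at most $\eps kN$ in total. A split of (R3) costs less than $k$, because all edges inside a core belong to $H^\circ$. A split of (R4) also costs less than $k$, and it leaves a terminal on each side. Every piece made by (R3) contains a terminal. So a piece that ends up with $j$ terminals accounts for at most $j$ splits of (R3) and (R4). This proves Property~\ref{it:cost}.

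For Property~\ref{it:conn}, suppose that such a set $Y$ separates two terminals of one part. If the part lies in a piece $Q$, then $Y\cap Q$ separates two consecutive terminals, and their monitor would have fired. Otherwise the part is the core of a cluster $C$ with more than $\nu$ points, and both terminals are unreported. The sets $C\cap Y$ and $C\setminus Y$ each contain one of them, and each has weight at most $(1-3\eps)k$ in $H^\circ$. By Lemma~\ref{lem:exp}, one of the two has at most $M$ points and at most $a$ terminals. This contradicts Lemma~\ref{lem:local}.

\paragraph{Runtime Analysis.} We have $NM=O(a^2n_H)$, so Lemma~\ref{lem:local} takes time $n_H\,n^{o(1)}$. By Fact~\ref{fact:half}, rule (R4) starts $O(N\log2N)$ monitors. Each runs on a piece with at most $M/\eps$ points. This proves Lemma~\ref{lem:dec}.

\subsection{The All-Pairs Algorithm}\label{sec:final}

Let $\beta=2+8\eps<3$. We first handle one threshold.

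\begin{lemma}\label{lem:threshold}
For any $k>0$, there is a deterministic data structure that processes the deletions in $G$ in total time $n^{1+o(1)}$. Given points $x\ne y$, in time $O(\log n)$ it either correctly asserts that $\lambda_G(x,y)>(1-3\eps)k$, or points to a stored $(x,y)$-cut $S$ with $\delta_G(S)\le\beta k$.
\end{lemma}

Let $K=2^{\lceil\sqrt{\log n}\rceil}$. We define a recursive data structure $\textsc{Oracle}(R)$ that answers these queries for $x,y\in R$. It is created only for sets $R$ with
\begin{equation}\label{eq:inv}
\delta_G(R)\le\beta k,
\end{equation}
and deletions preserve this inequality. The root call takes all points.

\paragraph{Algorithm.} Set $N_0=|R|$ and $N_{j+1}=\lfloor(1-\eps)N_j\rfloor$. Let $J=O(\eps^{-1}\log n)$ be the first index with $N_J<(K+2)/\eps$. On each level $j\le J$ we keep a set $A_j\subseteq R$ of \emph{active} points and a glued graph $H_j$ whose underlying graph is $G[R]$. On level $0$ every point is active and is a terminal by itself. Each level $j<J$ determines the next one as follows.
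\begin{enumerate}
\item Run Lemma~\ref{lem:dec} on $H_j$ with the bound $N_j$, and call its partition $\mathcal P_j$.
\item Keep a \emph{load} for each point, separately on each level. It starts as the weight of the point's edges that leave $R$. Each split of $\mathcal P_j$ adds the weight of every edge between its two sides to both endpoints. Thus the load of a part $P$, meaning the sum over its points, is at least $\delta_G(P)$.
\item When a split creates a part $P$ with load at most $\beta k$ and $|P|\le|R|/K$, \emph{release} $P$, unless it lies in a part released earlier on this level. To release $P$, store its points and create $\textsc{Oracle}(P)$ on the current graph. This respects \eqref{eq:inv}.
\item Let $A_{j+1}$ be $A_j$ without the parts released on level $j$. The terminals of $H_{j+1}$ are the nonempty sets $P\cap A_{j+1}$ for $P\in\mathcal P_j$. Every other point is a block by itself.
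\end{enumerate}
The partition $\mathcal P_j$ is only refined, and $A_{j+1}$ only shrinks. So $H_{j+1}$ starts with the single terminal $R$ and changes by legal updates. A point that becomes inactive is split off its block. After a split of $\mathcal P_j$ we first perform Step~3, and we declare a new terminal only if both new parts still meet $A_{j+1}$. When a terminal loses its last active point, we let this point remain a singleton terminal of $H_{j+1}$. It stays inactive and plays no role in Step~4.

On level $J$ we run a pair monitor on $H_J$ for every two terminals, starting when the later one is declared. Suppose that it fires with a set $Y$. By \eqref{eq:inv},
\[
\delta_G(Y)+\delta_G(R\setminus Y)=2\delta_{G[R]}(Y)+\delta_G(R)<2k+\beta k\le2\beta k.
\]
We store the lighter of the two sets. It has weight at most $\beta k$ in $G$. It continues to separate the two terminals, since terminals only shrink.

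A deletion is passed to every oracle that contains the edge. Each oracle processes it level by level.

\paragraph{Queries.} Each point of $R$ remembers the first released part, on any level, that contains it. To answer a query $x,y$ we distinguish three cases.
\begin{enumerate}[label=(Q\arabic*)]
\item If $x$ and $y$ remember the same part $P$, pass the query to $\textsc{Oracle}(P)$.
\item Otherwise, if at least one of them remembers a part, return the earliest such part.
\item Otherwise $x,y\in A_J$. If they lie in different terminals of $H_J$ whose monitor has fired, return the stored set. If not, assert that $\lambda_G(x,y)>(1-3\eps)k$.
\end{enumerate}

\paragraph{Correctness Analysis.} We first check the bounds that were passed to Lemma~\ref{lem:dec}.

\begin{claim}\label{clm:count}
For every $j\le J$, the graph $H_j$ has at most $N_j$ terminals in total.
\end{claim}
\begin{proof}
This holds for $j=0$. Assume that it holds for some $j<J$. The parts that ever occur in $\mathcal P_j$ form a binary tree with root $R$. Call a part \emph{live} if it meets $A_{j+1}$ right after it is created and tested in Step~3. The parent of a live part is live, and a new terminal is declared exactly when a part has two live children. So the number of terminals of $H_{j+1}$ is the number of leaves in the tree of live parts.

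These leaves are disjoint sets, and none of them was released. So each has more than $|R|/K$ points, or had load above $\beta k$ when it was created. At most $K$ leaves are of the first kind. The load of a point never decreases, and by \eqref{eq:inv} and Lemma~\ref{lem:dec} the loads sum to at most $\beta k+2(1+\eps)kN_j$. The number of leaves is therefore at most
\[
K+1+\frac{1+\eps}{1+4\eps}N_j\le K+1+(1-2\eps)N_j\le(1-\eps)N_j-1\le N_{j+1},
\]
where we used $\eps\le1/10$ and $\eps N_j\ge K+2$.
\end{proof}

\begin{claim}\label{clm:closed}
After each deletion, every $Y\subseteq R$ with $\delta_{G[R]}(Y)\le(1-3\eps)k$ is closed in every $H_j$.
\end{claim}
\begin{proof}
Every set is closed in $H_0$. If $Y$ is closed in $H_j$, then by Lemma~\ref{lem:dec} it separates no two terminals in one part of $\mathcal P_j$. Each block of $H_{j+1}$ is a single point or a union of terminals of $H_j$ from one part. So $Y$ is closed in $H_{j+1}$.
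\end{proof}

Case (Q1) is correct by induction on $|R|$. The part returned in (Q2) has weight at most $\beta k$. It contains exactly one of $x$ and $y$, since otherwise both would remember it. The set returned in (Q3) was checked above. Finally, suppose that the assertion in (Q3) is false. Then some $Y\subseteq R$ with $\delta_{G[R]}(Y)\le(1-3\eps)k$ separates $x$ from $y$. By Claim~\ref{clm:closed}, $Y$ is closed in $H_J$. So $x$ and $y$ lie in different terminals, and their monitor has fired, a contradiction.

\paragraph{Runtime Analysis.} Apart from its recursive calls, $\textsc{Oracle}(R)$ runs $J$ copies of Lemma~\ref{lem:dec} and at most $N_J^2=n^{o(1)}$ pair monitors. Loads and blocks are updated from the listed side of each split. This takes time $|R|\,n^{o(1)}$.

The parts released on one level are disjoint. So the children of $\textsc{Oracle}(R)$ have total size at most $J|R|$, and each has size at most $|R|/K$. The recursion has depth $O(\sqrt{\log n})$, and all its oracles have total size
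\[
n\cdot O(\eps^{-1}\log n)^{O(\sqrt{\log n})}=n^{1+o(1)}.
\]
An oracle receives only the deletions of its own edges, so the total time is $n^{1+o(1)}$. A query takes constant time at each depth. This proves Lemma~\ref{lem:threshold}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Run Lemma~\ref{lem:threshold} for $k_i=(1+\eps)^i/4$, for $i=0,1,\dots$, until $(1-3\eps)k_i$ exceeds the total weight. These are $\polylog m$ thresholds, and the last one always returns a cut. Given a query, take the least $i$ for which a cut $S$ is returned.

If $i=0$, then $\delta_G(S)<1$, so $\delta_G(S)=0$ and we answer $\tilde\lambda=0$. Otherwise we answer $\tilde\lambda=\beta k_i\ge\delta_G(S)$. The assertion for $k_{i-1}$ gives
\[
\tilde\lambda\le\frac{(2+8\eps)(1+\eps)}{1-3\eps}\,\lambda_G(x,y)=(2+O(\eps))\,\lambda_G(x,y).
\]
Dividing $\eps$ by a constant completes the proof.
\end{proof}

\appendix
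\section{Hardness of an Exact Threshold}

We prove Theorem~\ref{thm:lb} by a reduction from Orthogonal Vectors. We are given a set $U$ of $N$ nonzero vectors in $\{0,1\}^d$ and further vectors $b_1,\dots,b_N\in\{0,1\}^d$. Under SETH, no algorithm decides in time $N^{2-c}\operatorname{poly}(d)$ whether $\langle u,b_i\rangle=0$ for some $u\in U$ and some $i$ \cite{Wil05}. Write $|u|$ for the number of ones in $u$.

\paragraph{The Gadget.} The graph $G_0$ has vertices $s,t$, a vertex $v_j$ for each coordinate, and a vertex for each $u\in U$. Join $u$ to $v_j$ by a unit edge if $u_j=1$, and to $s$ by an edge of weight $|u|-1$, omitted if this is $0$. Join each $v_j$ to $s$ by $N$ parallel edges of weight $N+1$, and likewise to $t$.

Round $i$ begins with one deletion at each $v_j$: an edge to $t$ if coordinate $j$ of $b_i$ is $1$, and an edge to $s$ otherwise. The round ends by deleting an edge of the opposite kind at each $v_j$.

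During the round, the imbalance $N+1$ at $v_j$ exceeds the weight of its unit edges. So every $(s,t)$-mincut of $G_0$ puts $v_j$ with $s$ exactly when coordinate $j$ of $b_i$ is $1$. A vertex $u$ with $z=\langle u,b_i\rangle$ then contributes
\[
\min\{|u|-z,\;|u|-1+z\}=|u|-z-\mathbf 1[z=0].
\]
Hence $\lambda_{G_0}(s,t)=F_i-o_i$, where $o_i$ is the number of vectors in $U$ orthogonal to $b_i$, and
\[
F_i=d(N+1)(N-i)+\sum_{u\in U}\bigl(|u|-\langle u,b_i\rangle\bigr).
\]
All the $F_i$ can be computed from the vector $\sum_{u\in U}u$ in time $O(Nd)$.

\paragraph{Reusing One Threshold.} Let $k=2\max_iF_i+1$. Add a path $s=p_0,p_1,\dots,p_N=t$ whose $i$-th link consists of two parallel edges, of weights $k$ and $k-F_i$. In the middle of round $i$, delete the edge of weight $k$ from link $i$ and query the pair $p_{i-1},p_i$.

Apart from link $i$, these two vertices are joined by the other links and $G_0$ in series. Each other link has weight above $F_i$. Therefore
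\[
\lambda(p_{i-1},p_i)=(k-F_i)+(F_i-o_i)=k-o_i,
\]
so the query tells whether $o_i=0$. After subdividing parallel edges, the graph is simple and has $\Theta(Nd)$ vertices and edges, with polynomially-bounded weights. An algorithm with running time $O(n^{2-c})$ would thus solve Orthogonal Vectors in time $N^{2-c}\operatorname{poly}(d)$. \qed

\end{document}
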